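\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}

\title[Stratonovich transport and anomalous dissipation]{Symmetric-Stratonovich transport and anomalous dissipation for Gaussian velocity fields with memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

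\begin{abstract}
We study the symmetric-Stratonovich transport equation driven by an incompressible Gaussian field which has regularity $\alpha$ in space and is a fractional Brownian motion in time, with $\frac14<H<\frac12$. We construct solutions for $\alpha>\frac1{2H}-1$, well below the range of rough path theory. We then show that the conservation of energy predicted by the chain rule has the threshold $\alpha=\frac1{2H}$. Above it, no energy is lost as the diffusivity vanishes. Below it, every non-constant datum loses energy from time zero and relaxes exponentially fast, uniformly in the diffusivity, and particles released from one point separate at least like $t^{H/(1-2\alpha H)}$. This range contains fields which are $C^1$ in space. The same method proves anomalous dissipation for H\"older continuous Gaussian velocities of Ornstein--Uhlenbeck type, including the field with Kolmogorov spectrum and correlation times $|k|^{-1}$.
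\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a fractional Brownian motion with Hurst index $\frac14<H<\frac12$. The symmetric-Stratonovich integral of Russo and Vallois \cite{RV} is the limit in probability
\begin{equation}\label{sym}
\int_0^t Y_s\,d^0X_s=\lim_{\epsilon\downarrow0}\frac1{2\epsilon}\int_0^t Y_s\,(X_{s+\epsilon}-X_{s-\epsilon})\,ds .
\end{equation}
For $H>\frac13$, and for more general singular covariances, Ohashi and Russo \cite{OR} identified (\ref{sym}) with the rough integral under conditions of Malliavin type. They deduced that rough differential equations with $C^3_b$ coefficients are Stratonovich equations. They also observed that (\ref{sym}) can exist when the sewing lemma does not apply; see \cite{MP} for related results on trapezoidal sums.

This leaves the question of what Stratonovich \emph{equations} do beyond the reach of rough paths. The pathwise theory asks for about $\frac1H$ derivatives of the coefficients for uniqueness, and $\frac1H-1$ for existence \cite{Ly,Da}. For elliptic coefficients and $\frac13<H\le\frac12$, Matsuda and Mayorcas \cite{MM} obtained pathwise uniqueness above $\frac1H-1$. Below that exponent one would like to know whether solutions exist, and whether the chain rule, which is the reason for using (\ref{sym}), still holds.

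We answer both questions for the transport equation
\begin{equation}\label{spde}
d\theta_t+d^0W_t\cdot\nabla\theta_t=\kappa\Delta\theta_t\,dt\quad\text{on }\T^n,\qquad W_t(x)=\sum_\ell V_\ell(x)X^\ell_t .
\end{equation}
Here $n\ge2$, the $X^\ell$ are independent copies of $X$, and the $V_\ell$ are the divergence-free Fourier modes with amplitudes $|k|^{-n/2-\alpha}$. Thus $W_t$ belongs to $C^\beta$ for every $\beta<\alpha$. When $\kappa=0$, the chain rule predicts that $\|\theta_t\|_{L^2}$ is constant. A loss of energy which persists as $\kappa\downarrow0$ is called \emph{anomalous dissipation}.

For $H=\frac12$, (\ref{spde}) is Kraichnan's model \cite{Kr}. It dissipates anomalously when $\alpha<1$; see Bernard, Gaw\c{e}dzki and Kupiainen \cite{BGK}, Le Jan and Raimond \cite{LR}, and Rowan \cite{Ro}, who proved exponential decay uniformly in $\kappa$. These works use a closed equation for the two-point function, which exists because the velocity is white in time. For Gaussian velocities correlated in time, a phase diagram was proposed on partly heuristic grounds by Chaves et al.\ \cite{Ch}. Rowan \cite{Ro} showed that certain correlated variants do not dissipate anomalously, and Flandoli and Russo \cite{FlR} studied the effect of noise with $H>\frac12$ on the mean of the scalar. Anomalous dissipation is also known for specially constructed velocities, see e.g.\ \cite{DEIJ,CCS,AV}. We know of no earlier proof for a homogeneous Gaussian velocity with a power-law spectrum which is not white in time.

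\subsection{Summary of the main results}
We first state the results informally. Precise versions are in Section \ref{main}.

\begin{theorem}\label{intro1}
Let $\frac14<H<\frac12$ and $\alpha>\frac1{2H}-1$. Equation (\ref{spde}) has adapted solutions for every $\kappa\in[0,1]$, obtained as limits of rough path solutions with finitely many modes.
\begin{itemize}
\item If $\alpha>\frac1{2H}$, the energy lost by time $t$ tends to $0$ as $\kappa\downarrow0$.
\item If $\alpha<\frac1{2H}$, there are $c,C>0$, independent of $\kappa$, such that for every $\theta_0$ with mean zero,
\begin{equation}\label{introdecay}
\E\|\theta_t\|_{L^2}^2\le Ce^{-ct}\|\theta_0\|^2_{L^2}.
\end{equation}
Moreover, particle trajectories remain random, given $W$, in the limit $\kappa\downarrow0$.
\end{itemize}
\end{theorem}

Since $\frac1{2H}>1$, the anomaly occurs for fields which are continuously differentiable in space. This is impossible in Kraichnan's model. Since $\frac1{2H}<\frac1H-1$, the whole anomalous range lies below the existence threshold of rough path theory.

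The method also applies when the covariance is not singular, so that the velocity is a continuous function and the equation is a classical one.

\begin{theorem}\label{intro2}
Let $v(t,x)=\sum_\ell V_\ell(x)U_t^\ell$, where the $U^\ell$ are independent stationary Ornstein--Uhlenbeck processes with unit variance and correlation times $|k|^{-z}$. If $0<2\alpha<\min(z,2-z)$, then the solutions of $\partial_t\theta+v\cdot\nabla\theta=\kappa\Delta\theta$ satisfy (\ref{introdecay}) uniformly in $\kappa\in(0,1]$.
\end{theorem}

These are periodic versions of the ensembles of \cite{Ch}. The Kolmogorov exponent $\alpha=\frac13$ is covered for $\frac23<z<\frac43$.

\subsection{Idea of the proofs}
Fractional Brownian motion is a superposition of Ornstein--Uhlenbeck processes. Markov representations of this kind go back to Carmona and Coutin \cite{CC}; see also \cite{Mu}. We use one with independent components. Two particles, together with these components, then form a \emph{reversible} diffusion. Apart from the term in $\kappa$, its Dirichlet form contains only the operators $\partial_u+cV$, where $u$ is a noise variable. In the spirit of H\"ormander \cite{Ho}, we commute two of them. The bracket of a large-scale mode with the modes of wave number $N$, over the time scale $N^{-1/H}$, gains $\frac1{2H}-\alpha$ derivatives in the positions. In Theorem \ref{intro2} the diffusion is not reversible, and the commutator is replaced by a modified energy of the type used in hypocoercivity \cite{DMS}.

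As in \cite{Ro}, we turn this gain into a pointwise bound by Nash's argument \cite{Na}. No such bound can be expected in the noise variables. However, the semigroup contracts the norm which is $L^1$ in the position of one particle and $L^2$ in everything else, and this norm is enough.

Existence and conservation rest on a sewing lemma for functionals which change sign under time reversal. The forward--backward martingale decomposition of Lyons and Zheng \cite{LZ} removes the hypothesis on conditional expectations from the stochastic sewing lemma of L\^e \cite{Le}. We also use the relation between dissipation and the spreading of particles \cite{BGK,DE}.

Section \ref{prel} defines the models and Section \ref{gauss} introduces the Markov lift. The results are stated in Section \ref{main} and proved in Sections \ref{proofdiss} and \ref{proofex}. One technical lemma is proved in Section \ref{app}.

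\section{Preliminaries}\label{prel}

The torus $\T^n=(\R/2\pi\mathbb Z)^n$ carries the normalized Lebesgue measure, and $(\cdot,\cdot)$ is the inner product of $L^2(\T^n)$. We write $f_{s,t}=f_t-f_s$. The constants in $\lesssim$ and $\asymp$ depend only on $n,H,\alpha,z$ and on fixed auxiliary exponents. They never depend on $\kappa$ or on the approximation parameters $M$ and $m$ below.

Choose one $k$ from each pair $\pm k\in\mathbb Z^n\setminus\{0\}$, and an orthonormal basis $(e_{k,i})_{i<n}$ of $k^\perp$. Let $(V_\ell)$ enumerate the fields
\[
|k|^{-n/2-\alpha}e_{k,i}\cos(k\cdot x),\qquad |k|^{-n/2-\alpha}e_{k,i}\sin(k\cdot x),
\]
and put $|\ell|=|k|$. As $\alpha>0$, we have $\sum_\ell|V_\ell(x)|^2\lesssim1$. A translation acts on each cosine--sine pair by a rotation. Hence, for independent standard Gaussian variables $g_\ell$, the law of $\sum_{|\ell|\le M}g_\ell V_\ell$ is translation invariant. By Sobolev embedding, the $C^\beta$ norm of this field has all moments bounded uniformly in $M$ when $\beta<\alpha$.

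We need the following facts from rough path theory; see \cite[Theorem 10.9]{FH}, \cite{FR} and \cite[Chapters 10, 11, 15]{FV}.

\begin{lemma}\label{rough}
Let $\frac14<H<\frac12$. Consider a continuous centered Gaussian process on $[0,T]$ with $d$ independent components. Suppose each component has stationary increments, whose variance is a concave non-decreasing function bounded by $C_0t^{2H}$. Then the lifts of its piecewise linear interpolations converge in probability in a $q$-variation rough path metric, at a rate depending only on $H,T,C_0,d$. The flow of a system of smooth vector fields on a torus is a continuous function of the lift.
\end{lemma}

\noindent\textbf{The fractional model.} Let $X=(X^\ell)$ be independent two-sided fractional Brownian motions. Put $W^M=\sum_{|\ell|\le M}V_\ell X^\ell$ and $W=W^\infty$. Let $B,B'$ be independent Brownian motions in $\R^n$, independent of $X$. For $1\le M<\infty$ and $\kappa\in[0,1]$, let $\varphi_{s,t}$ be the flow of the rough differential equation
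\begin{equation}\label{rde}
dY_t=\sum_{|\ell|\le M}V_\ell(Y_t)\,dX^\ell_t+\sqrt{2\kappa}\,dB_t ,
\end{equation}
and let $\varphi'_{s,t}$ be the flow obtained with $B'$. These maps preserve volume, being limits of flows of divergence-free fields. The inverse flows are driven by the time-reversed noises, so $(\varphi_{0,t}^{-1},\varphi'^{-1}_{0,t})$ has the law of $(\varphi_{0,t},\varphi'_{0,t})$. The solution of (\ref{spde}) with $W^M$ in place of $W$ is given by the Feynman--Kac formula (compare \cite{DFS}), which we take as its definition:
\[
\theta^{M,\kappa}_t=\cK_{0,t}\theta_0,\qquad \cK_{s,t}\phi=\E[\phi\circ\varphi_{s,t}^{-1}\mid X].
\]
The random operators $\cK_{s,t}$ contract every $L^q(\T^n)$, and $\cK_{0,t}=\cK_{s,t}\cK_{0,s}$. When $\kappa=0$ they are isometries.

Write $Y_t=\varphi_{0,t}(x)$, $Y'_t=\varphi'_{0,t}(x')$ and $r_t=Y_t-Y_t'\in\T^n$. The law of $r_t$ depends only on $r=x-x'$, and we write $\E_r$ accordingly. Time reversal and translation invariance give
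\begin{equation}\label{energy}
\E\|\theta^{M,\kappa}_t\|_{L^2}^2=\E_0[\Theta(r_t)],\qquad \Theta(r)=\int\theta_0(x)\theta_0(x-r)\,dx .
\end{equation}

\noindent\textbf{The Ornstein--Uhlenbeck model.} Let $(U^\ell)$ be independent centered stationary Gaussian processes with covariances $e^{-|\ell|^z|t-s|}$. Put $v^M=\sum_{|\ell|\le M}V_\ell U^\ell$ and $v=v^\infty$. All the above applies with $dY=v^M(t,Y)\,dt+\sqrt{2\kappa}\,dB$ in place of (\ref{rde}). In this case $\theta^{M,\kappa}$ is the usual solution of $\partial_t\theta+v^M\cdot\nabla\theta=\kappa\Delta\theta$.

\section{The Gaussian space and a Markov lift}\label{gauss}

\subsection{Approximation of the fractional noise}\label{approx}
Since $H<\frac12$, there is $c_H>0$ such that
\[
|t|^{2H}=2\int_0^\infty(1-e^{-\lambda|t|})\,\nu(d\lambda),\qquad \nu(d\lambda)=c_H\lambda^{-1-2H}d\lambda .
\]
For integers $1\le a<m^2$, put $\lambda_a=a/m$ and $c_a=\nu([\lambda_a,\lambda_a+1/m))^{1/2}$. Let $U^{a,\ell}$ be independent stationary Ornstein--Uhlenbeck processes with covariances $e^{-\lambda_a|t-s|}$, and set
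\[
X^{m,\ell}_t=\sum_ac_a(U^{a,\ell}_t-U^{a,\ell}_0).
\]
The variance of the increments of $X^{m,\ell}$ is concave, non-decreasing, at most $t^{2H}$, and tends to $t^{2H}$ as $m\to\infty$. With $X^m$ in place of $X$, (\ref{rde}) is an ordinary Stratonovich equation. For fixed $M$, the finite-dimensional distributions of the noise converge. By the uniformity in Lemma \ref{rough}, the noise and the flows $\varphi,\varphi'$ therefore converge jointly in law to those of the fractional model.

In the fractional model we shall prove our estimates for $X^m$, and then let $m\to\infty$. Given $M$, we take $m$ so large that
\begin{equation}\label{tail}
\sum_{\lambda_a\ge N^{1/H}}c_a^2\asymp N^{-2},\qquad 1\le N\le M .
\end{equation}

\subsection{The two-point semigroup}
In both models, $\xi_t=(Y_t,Y'_t,U_t)$ is now a finite-dimensional diffusion. Write $y=(x,x')$, and let $\mu$ be the standard Gaussian measure in the noise variable $u$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(dy\,\mu(du))$, and $\nabla=\nabla_y$. The norm of a family of functions is the $\ell^2$ sum of their norms.

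For a divergence-free field $V$ on $\T^n$, put $\widehat V=V(x)\cdot\nabla_x+V(x')\cdot\nabla_{x'}$. This operator is antisymmetric. The generator $\cL$ of $\xi$ and the form $\cD(\psi)=-\langle\cL\psi,\psi\rangle$ are as follows, with sums over $|\ell|\le M$.

In the fractional model, let $\cX_{a,\ell}=\partial_{u_{a,\ell}}+c_a\widehat V_\ell$, so that $\cX_{a,\ell}^*=u_{a,\ell}-\cX_{a,\ell}$. Then
\[
\cL=-\sum_{a,\ell}\lambda_a\cX_{a,\ell}^*\cX_{a,\ell}+\kappa\Delta_y,\qquad
\cD(\psi)=\sum_{a,\ell}\lambda_a\|\cX_{a,\ell}\psi\|^2+\kappa\|\nabla\psi\|^2 .
\]
In particular $\xi$ is reversible with respect to $dy\,\mu(du)$.

In the Ornstein--Uhlenbeck model, $\cL=\cA+\cL_0$, where
\[
\cA=\sum_\ell u_\ell\widehat V_\ell,\qquad \cL_0=\sum_\ell|\ell|^z(\partial_{u_\ell}^2-u_\ell\partial_{u_\ell})+\kappa\Delta_y .
\]
Here $\cA$ is antisymmetric and $\cD(\psi)=\sum_\ell|\ell|^z\|\partial_{u_\ell}\psi\|^2+\kappa\|\nabla\psi\|^2$. The adjoint of $\cL$ is its conjugate under $u\mapsto-u$.

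Let $T_t$ be the semigroup of $\xi$. Let $\mathscr S$ be the space of smooth functions each of whose derivatives is $O(e^{C|u|})$ for some $C$. The coefficients of the equation for $\xi$ and their derivatives grow at most linearly in $u$, and $U$ is Gaussian. Differentiating the flow thus shows that $T_t$ preserves $\mathscr S$. For $f\in\mathscr S$ we have $\partial_tT_tf=\cL T_tf$, and
\begin{equation}\label{diss}
\|T_tf\|^2+2\int_0^t\cD(T_sf)\,ds=\|f\|^2 .
\end{equation}

For $K\in\{1,2,4,\dots\}$, let $P_K$ be the projection on the frequencies $\eta\in\mathbb Z^{2n}$ with $|\eta|_\infty<K$, and let $\Pi_K=P_{2K}-P_K$. Thus $P_1$ is the average over $y$. Define
\[
\|f\|_*^2=\iint\Big(\int|f(x,x',u)|\,dx'\Big)^2dx\,\mu(du).
\]

\begin{lemma}\label{contract}
We have $P_1T_t=T_tP_1$, $\|T_tf\|_*\le\|f\|_*$ and $\|P_Kf\|\lesssim K^{n/2}\|f\|_*$.
\end{lemma}

\begin{proof}
Write $T_tf(x,x',u)=\E[f(\varphi_{0,t}(x),\varphi'_{0,t}(x'),U_t)\mid U_0=u]$. Both maps preserve volume and $U$ does not depend on $(x,x')$. This gives the first claim. By Minkowski's inequality it also gives
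\[
\|T_tf(\cdot,u)\|_{L^2_xL^1_{x'}}\le\E\big[\|f(\cdot,U_t)\|_{L^2_xL^1_{x'}}\mid U_0=u\big].
\]
The second claim follows from Jensen's inequality and the invariance of $\mu$. The third is Bernstein's inequality in $x'$.
\end{proof}

\subsection{Functionals which are odd under time reversal}
The next lemma is a discrete form of the decomposition of \cite{LZ}. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

\begin{lemma}\label{odd}
Let $\xi$ be a stationary reversible Markov process. Let $E_0$ be a functional of $\xi|_{[0,h]}$ which changes sign when this path is reversed, and let $E_j$ be its shift by $jh$. Then, for $p\ge2$,
\[
\Big\|\sum_{j<J}E_j\Big\|_p\le C_p\sqrt J\,\|E_0\|_p .
\]
\end{lemma}

\begin{proof}
Put $g(\xi_0)=\E[E_0\mid\xi_0]$. By reversibility, $\E[E_0\mid\xi_h]=-g(\xi_h)$. Hence the variables $E_j-g(\xi_{jh})$ are martingale differences, and the variables $E_j+g(\xi_{(j+1)h})$ are backward martingale differences. The two sums add up to $2\sum_{j<J}E_j+g(\xi_{Jh})-g(\xi_0)$. Apply Burkholder's inequality to each.
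\end{proof}

\section{Main results}\label{main}

The first three theorems concern the fractional model with $\frac14<H<\frac12$.

\begin{theorem}\label{exist}
Let $\alpha>\frac1{2H}-1$ and $\theta_0\in L^2(\T^n)$. Let $M_i\to\infty$ and $\kappa_i\to\kappa\in[0,1]$. Along a subsequence, $\theta_t^{M_i,\kappa_i}$ converges weakly in $L^2(\Omega\times\T^n)$ for every $t\ge0$. Every such limit $\theta$ is adapted to $X$ and weakly continuous in $t$. For every smooth $\phi$ and $t>0$, it satisfies
\begin{equation}\label{weak}
(\theta_t,\phi)=(\theta_0,\phi)+\kappa\int_0^t(\theta_s,\Delta\phi)\,ds+\lim_{\epsilon\downarrow0}\frac1{2\epsilon}\int_0^t\big(\theta_s,W_{s-\epsilon,s+\epsilon}\cdot\nabla\phi\big)\,ds ,
\end{equation}
where the limit exists in $L^2(\Omega)$.
\end{theorem}

\begin{theorem}\label{anom}
Suppose that $\delta=\frac1{2H}-\alpha\in(0,1)$. There are $c,C>0$, depending only on $n,H,\alpha$, such that the following holds whenever $M^{2\delta-2}\le\kappa\le1$.
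\begin{enumerate}
\item[(a)] For all $x,x'$ and $0<t\le1$, the law of $Y_t-Y'_t$ has a density bounded by $Ct^{-n/(2\delta)}$.
\item[(b)] For $\theta_0\in L^2(\T^n)$ and $0<t\le1$, we have $\E\|\theta^{M,\kappa}_t\|^2_{L^2}\le Ct^{-n/(2\delta)}\|\theta_0\|_{L^1}^2$.
\item[(c)] If $\theta_0\in L^2(\T^n)$ has mean zero, then
\begin{align*}
\E\|\theta^{M,\kappa}_t\|^2_{L^2}&\le(1-c\,t^{n/\delta})\|\theta_0\|_{L^2}^2,&&0\le t\le1,\\
\E\|\theta^{M,\kappa}_t\|^2_{L^2}&\le Ce^{-ct}\|\theta_0\|_{L^2}^2,&&t\ge0 .
\end{align*}
\end{enumerate}
\end{theorem}

The condition on $M$ says that the cut-off lies beyond the scale at which diffusion takes over. Some such condition is needed, since energy is conserved when $\kappa=0$ and $M<\infty$. It holds if $M\to\infty$ before $\kappa\downarrow0$. The exponent $\frac1{2H}$ cannot be increased:

\begin{theorem}\label{cons}
Let $\alpha>\frac1{2H}$. For every $\theta_0\in L^2(\T^n)$ and $t>0$,
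\[
\lim_{\kappa\downarrow0}\ \sup_M\Big(\|\theta_0\|_{L^2}^2-\E\|\theta_t^{M,\kappa}\|_{L^2}^2\Big)=0 .
\]
\end{theorem}

\begin{theorem}\label{ou}
In the Ornstein--Uhlenbeck model, suppose that $0<2\alpha<\min(z,2-z)$, and put $\delta=\frac14(\min(z,2-z)-2\alpha)$. For $\kappa\in(0,1]$, let $\theta^\kappa$ solve $\partial_t\theta+v\cdot\nabla\theta=\kappa\Delta\theta$. Then $\theta^\kappa$ satisfies the bounds (b) and (c) of Theorem \ref{anom}, with constants depending only on $n,\alpha,z$. In particular, for $\theta_0$ with mean zero and every $t>0$,
\[
\inf_{0<\kappa\le1}\ \kappa\,\E\int_0^t\|\nabla\theta^\kappa_s\|^2_{L^2}\,ds\ge c\min(t,1)^{n/\delta}\|\theta_0\|^2_{L^2}.
\]
\end{theorem}

We return to the fractional model and pass to the inviscid limit.

\begin{corollary}\label{cor}
Let $\delta=\frac1{2H}-\alpha\in(0,1)$, $\kappa_i\downarrow0$ and $\kappa_i\ge M_i^{2\delta-2}$.
\begin{enumerate}
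\item Every limit in Theorem \ref{exist} solves (\ref{weak}) with $\kappa=0$ and satisfies (b) and (c).
\item Start $Y$ and $Y'$ from the same uniformly distributed point, independent of the noise. The laws of $(W^{M_i},Y,Y')$ are tight. Under every limit law, both $Y$ and $Y'$ solve
\[
Y_t=Y_0+\lim_{\epsilon\downarrow0}\frac1{2\epsilon}\int_0^tW_{s-\epsilon,s+\epsilon}(Y_s)\,ds ,
\]
and $\PP\big(|Y_t-Y'_t|\le\rho\,t^{H/(1-2\alpha H)}\big)\le C\rho^n$ for $\rho>0$ and $0<t\le1$.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not prove that the limit in Theorem \ref{exist} is unique. The endpoint $\alpha=\frac1{2H}$ and the case $H>\frac12$ are not treated. We do not prove that the range in Theorem \ref{ou} is optimal. The point $(\alpha,z)=(\frac13,\frac23)$ lies on its boundary and is not covered.
\end{remark}

\section{Proofs of Theorems \ref{anom} and \ref{ou}}\label{proofdiss}

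Both theorems follow from one estimate.

\begin{proposition}\label{smooth}
Assume the hypotheses of Theorem \ref{anom}, or those of Theorem \ref{ou} together with $M^{z-2}\le\kappa$. Then, for $f\in\mathscr S$ and dyadic $K\ge1$,
\[
\int_0^\infty\|\Pi_KT_tf\|^2dt\lesssim K^{-2\delta}\|f\|^2 .
\]
\end{proposition}

By Lemma \ref{contract} we may assume $P_1f=0$. The next lemma, proved in Section \ref{app}, expresses a function of frequency $K$ through the velocity modes of a higher frequency $N$. Let $\cN=\{j:N\le|j|<2N\}$ and $\cN_1=\{i:|i|=1\}$.

\begin{lemma}\label{frame}
There is $L_0$ with the following property. Let $N\ge L_0K$, and let $(Z_\iota)$ be one of the two families
\[
(N^\alpha V_j)_{j\in\cN},\qquad \big(N^{\alpha-1}[V_i,V_j]\big)_{(i,j)\in\cN_1\times\cN}.
\]
Then there are linear operators $G_\iota=G_\iota\Pi_K$ and $R=R\Pi_K$ on $L^2(\T^{2n})$ such that
\begin{gather*}
\sum_\iota\widehat Z_\iota G_\iota\phi=\Pi_K\phi+R\phi,\qquad P_KR=0,\\
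\|G\phi\|+N^{-1}\|\nabla G\phi\|\lesssim K^{-1}\|\phi\|,\qquad \|R\phi\|\lesssim(K/N)^{n/2}\|\phi\| .
\end{gather*}
\end{lemma}

We take $N=LK$, where $L\ge L_0$ is a large constant to be chosen. Constants which depend on $L$ are written $C_L$; all others are independent of $L$.

\subsection{The fractional model}
Let $\psi\in\mathscr S$ with $P_1\psi=0$, and put $S=\sup_KK^\delta\|\Pi_K\psi\|<\infty$. We write $\cD=\cD(\psi)$ and prove that
\begin{equation}\label{coercive}
S\lesssim\cD^{1/2}.
\end{equation}
Together with (\ref{diss}), this gives Proposition \ref{smooth}. As $0<\delta<1$,
\begin{equation}\label{besov}
\|(I-P_K)\psi\|\lesssim K^{-\delta}S,\qquad\|\nabla P_K\psi\|\lesssim K^{1-\delta}S .
\end{equation}

If $2N>M$, the condition on $\kappa$ gives
\[
K^\delta\|\Pi_K\psi\|\le K^{\delta-1}\|\nabla\psi\|\le C_LM^{\delta-1}\kappa^{-1/2}\cD^{1/2}\le C_L\cD^{1/2}.
\]
Assume from now on that $2N\le M$. With sums over the indices $a$ such that $\lambda_a\ge N^{1/H}$, define
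\[
\sigma^2=\sum_ac_a^2,\qquad w_\ell=\sigma^{-1}\sum_ac_au_{a,\ell},\qquad \cX_\ell=\sigma^{-1}\sum_ac_a\cX_{a,\ell}.
\]
By (\ref{tail}), $\sigma\asymp N^{-1}$. The $w_\ell$ are part of an orthonormal system of coordinates for $u$, and in these coordinates $\cX_\ell=\partial_{w_\ell}+\sigma\widehat V_\ell$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{Xbound}
\sum_\ell\|\cX_\ell\psi\|^2\le N^{-1/H}\cD .
\end{equation}
Let $\bar\psi$ be the Gaussian average of $\psi$ over the variables $w_\ell$, the other coordinates being fixed.

\smallskip
\noindent\textbf{The fluctuation $\psi-\bar\psi$.} Split $\psi=P_K\psi+(I-P_K)\psi$, and write $\widehat V_\ell$ in divergence form on the second piece. Since $\sum|V_\ell|^2\lesssim1$, (\ref{besov}) gives
\[
\Big(\sum_\ell\|\Pi_K\widehat V_\ell\psi\|^2\Big)^{1/2}\lesssim\|\nabla P_K\psi\|+K\|(I-P_K)\psi\|\lesssim K^{1-\delta}S .
\]
By the Gaussian Poincar\'e inequality and (\ref{Xbound}),
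\begin{equation}\label{fluct}
\|\Pi_K(\psi-\bar\psi)\|\le\Big(\sum_\ell\|\Pi_K\partial_{w_\ell}\psi\|^2\Big)^{1/2}\lesssim N^{-\frac1{2H}}\cD^{1/2}+L^{-1}K^{-\delta}S .
\end{equation}

\smallskip
\noindent\textbf{The average $\bar\psi$.} Put $\phi=\Pi_K\bar\psi$. Apply Lemma \ref{frame} to the family of brackets, and put $g_{ij}=G_{ij}\phi$. These functions do not depend on $w$, so $\cX_\ell^*g_{ij}=w_\ell g_{ij}-\sigma\widehat V_\ell g_{ij}$. The orthonormality of the $w_\ell$ and the bound $\sum|V_\ell|^2\lesssim1$ yield
\[
\sum_j\Big\|\sum_i\cX_i^*g_{ij}\Big\|^2+\sum_i\Big\|\sum_j\cX_j^*g_{ij}\Big\|^2\lesssim\|g\|^2+\sigma^2\|\nabla g\|^2\lesssim K^{-2}\|\phi\|^2 .
\]
We have $\widehat Z_{ij}=N^{\alpha-1}\sigma^{-2}[\cX_i,\cX_j]$. Hence, by (\ref{Xbound}),
\begin{align*}
\Big|\sum_{i,j}\langle\widehat Z_{ij}\psi,g_{ij}\rangle\Big|
&=N^{\alpha-1}\sigma^{-2}\Big|\sum_{i,j}\langle\cX_j\psi,\cX_i^*g_{ij}\rangle-\langle\cX_i\psi,\cX_j^*g_{ij}\rangle\Big|\\
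&\lesssim N^{\alpha+1-\frac1{2H}}K^{-1}\cD^{1/2}\|\phi\|=LN^{-\delta}\cD^{1/2}\|\phi\| .
\end{align*}
On the other hand,
\[
\|\phi\|^2=\langle\psi,\phi\rangle=-\sum_{i,j}\langle\widehat Z_{ij}\psi,g_{ij}\rangle-\langle(I-P_K)\psi,R\phi\rangle .
\]
As $n\ge2$, we conclude that $\|\phi\|\lesssim LN^{-\delta}\cD^{1/2}+L^{-1}K^{-\delta}S$.

Adding (\ref{fluct}) and taking the supremum over $K$, we obtain $S\le C_L\cD^{1/2}+CL^{-1}S$. Choosing $L\ge2C$ proves (\ref{coercive}).

\subsection{The Ornstein--Uhlenbeck model}
Put $\omega=\frac12\min(z,2-z)$, so that $2\delta=\omega-\alpha$. Let $\|f\|=1$, $P_1f=0$ and $\psi=\psi_t=T_tf$. Write $\cD=\cD(\psi_t)$, so that $\int_0^\infty\cD\,dt\le\frac12$. Fix $T<\infty$ and put
\[
S=\sup_KK^\delta\Big(\int_0^T\|\Pi_K\psi\|^2dt\Big)^{1/2}<\infty .
\]
Then $\int_0^T\|(I-P_K)\psi\|^2dt\lesssim K^{-2\delta}S^2$ for every $K\ge1$, and in particular $\int_0^T\|\psi\|^2dt\lesssim S^2$. We must bound $S$ independently of $T$.

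If $\kappa K^2>K^z$ or $2N>M$, then $\kappa K^2\ge K^z/C_L$. The term $\kappa\|\nabla\psi\|^2$ in $\cD$ then gives
\[
\int_0^T\|\Pi_K\psi\|^2dt\le C_LK^{-z}\le C_LK^{-2\delta}.
\]
Assume from now on that $\kappa K^2\le K^z$ and $2N\le M$.

Let $\bar\psi$ be the average of $\psi$ over $(u_j)_{j\in\cN}$, and put $\phi=\Pi_K\bar\psi$. By the Poincar\'e inequality,
\begin{equation}\label{poinc}
\|\psi-\bar\psi\|\le K^{-z/2}\cD^{1/2}.
\end{equation}
Apply Lemma \ref{frame} to the first family, and define the linear operator
\[
\cO\psi=\sum_{j\in\cN}u_jG_j\bar\psi .
\]
It commutes with $\partial_{u_\ell}$ for $\ell\notin\cN$. Its range is orthogonal to the functions which do not depend on $(u_j)_{j\in\cN}$. Moreover, for every $F\in\mathscr S$,
\[
K\|\cO F\|+\|\nabla\cO F\|\le C_L\|\Pi_KF\| .
\]
We also use the Gaussian inequality $\|u_1F\|^2\le2\|F\|^2+4\|\partial_{u_1}F\|^2$, which follows by integration by parts. After a rotation of $u$ for each fixed $y$, it gives
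\begin{equation}\label{hardy}
\Big\|F\sum_\ell u_\ell V_\ell(x)\Big\|\lesssim\|F\|+\|\nabla_uF\| ,
\end{equation}
and likewise with $x'$. Note that $\|\nabla_u\psi\|^2\le\cD$.

Now differentiate in time:
\begin{align*}
\frac d{dt}\langle\psi,\cO\psi\rangle
&=\langle\cA\bar\psi,\cO\psi\rangle-\langle\psi-\bar\psi,\cA\cO\psi\rangle+\langle\psi-\bar\psi,\cO\cA\psi\rangle\\
&\quad+\langle\cL_0\psi,\cO\psi\rangle+\langle\psi,\cO\cL_0\psi\rangle=:I_1+I_2+I_3+I_4+I_5 .
\end{align*}

\noindent\textbf{The term $I_1$.} Averaging over $(u_j)_{j\in\cN}$ and using Lemma \ref{frame},
\[
I_1=\sum_{j\in\cN}\langle\widehat V_j\bar\psi,G_j\bar\psi\rangle=-N^{-\alpha}\Big(\|\phi\|^2+\langle(I-P_K)\psi,R\phi\rangle\Big).
\]

\noindent\textbf{The terms $I_2$ and $I_3$.} By (\ref{hardy}),
\[
\|\cA\cO\psi\|\lesssim\|\nabla\cO\psi\|+\|\nabla_u\nabla\cO\psi\|\le C_L(\|\psi\|+\cD^{1/2}).
\]
Writing $\cA$ in divergence form and using (\ref{hardy}) again,
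\[
\|\cO\cA\psi\|\le C_LK^{-1}\|\Pi_K\cA\psi\|\le C_L(\|\psi\|+\cD^{1/2}).
\]
So (\ref{poinc}) gives $|I_2|+|I_3|\le C_LK^{-z/2}\cD^{1/2}(\|\psi\|+\cD^{1/2})$.

\noindent\textbf{The term $I_4$.} We have $|I_4|\le\cD^{1/2}\cD(\cO\psi)^{1/2}$, and
\begin{align*}
\cD(\cO\psi)&=\sum_{j\in\cN}|j|^z\|G_j\bar\psi\|^2+\sum_{\ell\notin\cN}|\ell|^z\|\cO\partial_{u_\ell}\psi\|^2+\kappa\|\nabla\cO\psi\|^2\\
&\le C_L\big(K^{z-2}\|\psi\|^2+K^{-2}\cD\big).
\end{align*}

\noindent\textbf{The term $I_5$.} The part of $\cL_0$ with $\ell\in\cN$ is annihilated by $\cO$. The part with $\ell\notin\cN$ contributes
\[
-\sum_{\ell\notin\cN}|\ell|^z\langle\partial_{u_\ell}\psi,\cO\partial_{u_\ell}\psi\rangle,
\]
which is at most $C_LK^{-1}\cD$ in absolute value. The Laplacian contributes
\[
\kappa|\langle\psi-\bar\psi,\cO\Delta_y\psi\rangle|\le C_LK^{-z/2}\cD^{1/2}\kappa\|\nabla\psi\|\le C_LK^{-z/2}\cD .
\]

Altogether,
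\[
|I_2|+\dots+|I_5|\le C_LK^{-\omega}\cD^{1/2}(\|\psi\|+\cD^{1/2}).
\]
Integrate over $[0,T]$ and use $|\langle\psi,\cO\psi\rangle|\le C_LK^{-1}$. We obtain
\[
\int_0^T\|\phi\|^2dt\le CL^{-1}K^{-2\delta}S^2+C_LK^{\alpha-\omega}(1+S).
\]
With (\ref{poinc}) and $\alpha-\omega=-2\delta$, this yields $S^2\le CL^{-1}S^2+C_L(1+S)$. Hence $S\lesssim1$ for a large $L$. This completes the proof of Proposition \ref{smooth}.

\subsection{From smoothing to dissipation}
The following argument applies to both models. If $P_1f=0$, then (\ref{diss}) and Proposition \ref{smooth} give
\[
t\|T_tf\|^2\le\int_0^t\|T_sf\|^2ds\lesssim\|f\|^2 .
\]
By the semigroup property,
\begin{equation}\label{gap}
\|T_tf\|\lesssim e^{-ct}\|f\|\qquad\text{if }P_1f=0 .
\end{equation}

Next let $f\in\mathscr S$ be arbitrary and $0<t\le1$. Bound $\|T_tf\|^2$ by the average of $\|T_sf\|^2$ over $[t/2,t]$. Apply Lemma \ref{contract} to $P_KT_sf$, and Proposition \ref{smooth}, started from $T_{t/2}f$, to $(I-P_K)T_sf$. This gives
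\[
\|T_tf\|\lesssim K^{n/2}\|f\|_*+t^{-1/2}K^{-\delta}\|T_{t/2}f\| .
\]
Take $K\asymp(At^{-1/2})^{1/\delta}$ with $A$ large. The finite number $\Lambda=\sup_{t\le1}t^{n/(4\delta)}\|T_tf\|$ then satisfies $\Lambda\le C_A\|f\|_*+CA^{-1}\Lambda$. Therefore
\begin{equation}\label{nash}
\|T_tf\|\lesssim t^{-n/(4\delta)}\|f\|_*,\qquad0<t\le1 .
\end{equation}
The same holds for $T_t^*$, which is either $T_t$ or its conjugate under $u\mapsto-u$.

Let $\Theta$ and $b$ be smooth functions on $\T^n$, and put $f=\Theta(x-x')$ and $g=b(x-x')$. Then $\|f\|_*=\|\Theta\|_{L^1}$, $\|g\|_*=\|b\|_{L^1}$, and
\[
\int b(r)\,\E_r[\Theta(r_t)]\,dr=\langle T_tf,g\rangle=\langle T_{t-s}f,T_s^*g\rangle .
\]
The function $r\mapsto\E_r[\Theta(r_t)]$ is continuous, so we may let $b$ approach a Dirac mass. Using (\ref{nash}) with $s=t/2$, and then (\ref{gap}) and (\ref{nash}) with $s=1$, we find
\begin{align}
\sup_r|\E_r[\Theta(r_t)]|&\lesssim t^{-n/(2\delta)}\|\Theta\|_{L^1},&&0<t\le1,\label{dens}\\
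\sup_r|\E_r[\Theta(r_t)]|&\lesssim e^{-ct}\|\Theta\|_{L^2},&&t\ge1,\quad\textstyle\int\Theta=0 .\label{dec}
\end{align}
In the fractional model, these bounds survive the limit $m\to\infty$ by Section \ref{approx}.

Inequality (\ref{dens}) is (a). For the function $\Theta$ in (\ref{energy}) we have $\|\Theta\|_{L^1}\le\|\theta_0\|_{L^1}^2$ and $\|\Theta\|_{L^2}\le\|\theta_0\|_{L^2}^2$. This gives (b) and the second bound in (c), first for smooth $\theta_0$ and then by density.

For the first bound in (c), let $(\theta_{0,k})$ be the Fourier coefficients of $\theta_0$. Then (\ref{energy}) reads
\[
\E\|\theta^{M,\kappa}_t\|_{L^2}^2=\sum_{k\ne0}|\theta_{0,k}|^2\,\E_0[\cos(k\cdot r_t)] .
\]
By (a), the distance from $k\cdot r_t$ to $2\pi\mathbb Z$ exceeds $ct^{n/(2\delta)}$ with probability at least $\frac12$, for every $k\neq0$. Hence $\E_0[\cos(k\cdot r_t)]\le1-c't^{n/\delta}$. This proves Theorem \ref{anom}.

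For Theorem \ref{ou}, it remains to let $M\to\infty$ with $\kappa$ fixed. For bounded $\theta_0$, the energy estimate and the maximum principle give
\[
\|\theta_t^{M,\kappa}-\theta_t^\kappa\|_{L^2}^2\le\frac{\|\theta_0\|_\infty^2}{2\kappa}\int_0^t\|v^M-v\|_{L^2}^2\,ds .
\]
The expectation of the right side tends to $0$. General data follow by density. The last assertion of the theorem follows from (c) and the energy identity. \qed

\section{Proofs of Theorems \ref{exist} and \ref{cons}}\label{proofex}

We work with $X^m$ and abbreviate $W=\sum_{|\ell|\le M}V_\ell X^{m,\ell}$ until we pass to the limit. We start $y_t=(Y_t,Y'_t)$ from the uniform law on $\T^{2n}$, independently of the noise. Then $\xi$ is stationary and reversible. Increments of $Y$ refer to its lift to $\R^n$. For $\beta<\alpha$ and $p<\infty$,
\begin{equation}\label{Wmom}
\big\|\,\|W_{s,t}\|_{C^\beta}\big\|_p\lesssim|t-s|^H .
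\end{equation}

\subsection{A sewing lemma}
Let $F(y,w)$ be smooth in $y$ and linear in the vector field $w$. Define the Stratonovich integral and its trapezoidal approximation
\[
I_{s,t}=\int_s^tF(y_\tau,\circ\,dW_\tau),\qquad A_{s,t}=\tfrac12\big(F(y_s,W_{s,t})+F(y_t,W_{s,t})\big).
\]

\begin{lemma}\label{sew}
Let $p\ge2$ and $\gamma>\frac12$. Suppose that
\[
\|F(y_s,W_{s',t'})-F(y_t,W_{s',t'})\|_p\le\Gamma h^\gamma
\]
whenever $h\le1$ and $s,t,s',t'\in[0,h]$. Then $\|I_{0,h}-A_{0,h}\|_p\lesssim\Gamma h^\gamma$ for $h\le1$.
\end{lemma}

\begin{proof}
If $\tau$ is the midpoint of $[s,t]$, then
\[
2(A_{s,t}-A_{s,\tau}-A_{\tau,t})=F(y_s,W_{\tau,t})-F(y_\tau,W_{\tau,t})+F(y_t,W_{s,\tau})-F(y_\tau,W_{s,\tau}).
\]
This is a functional of $\xi|_{[s,t]}$ which changes sign under reversal. By Lemma \ref{odd}, the trapezoidal sums over the dyadic partitions of $[0,h]$ of levels $j$ and $j+1$ differ by at most $C2^{j/2}\Gamma(2^{-j}h)^\gamma$ in $L^p$. These bounds are summable. As $y$ and $W$ are semimartingales, the sums converge to $I_{0,h}$ in probability.
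\end{proof}

\subsection{Proof of Theorem \ref{exist} and Corollary \ref{cor}}
Fix $\frac1{2H}-1<\beta<\min(\alpha,1)$, which is possible since $H>\frac14$. Put $\gamma=(1+\beta)H>\frac12$.

First take $F(y,w)=w(x)$, so that $Y_{s,t}=I_{s,t}+\sqrt{2\kappa}B_{s,t}$. The number $\mathsf a=\sup_{h\le1}h^{-H}\|Y_{0,h}\|_p$ is finite for fixed $m$ and $M$. By H\"older's inequality with exponents $\frac p{1-\beta}$ and $\frac p\beta$, and by (\ref{Wmom}), Lemma \ref{sew} applies with $\Gamma\lesssim\mathsf a^\beta$. Hence $\mathsf a\lesssim1+\mathsf a^\beta$, and so
\begin{equation}\label{one}
\|Y_{s,t}\|_p\lesssim|t-s|^H,\qquad|t-s|\le1 .
\end{equation}

Next take $F(y,w)=\chi(x)w(x)$ for a smooth matrix-valued function $\chi$. In the rest of this subsection, constants may depend on $\chi$ and $t$. By (\ref{one}) and Lemma \ref{sew}, the functional $E_s=I_{s,s+\epsilon}-A_{s,s+\epsilon}$ satisfies $\|E_s\|_p\lesssim\epsilon^\gamma$, and $\|I_{s,s+\epsilon}\|_p\lesssim\epsilon^H$. Let $\epsilon\le\min(t,1)$. A change of variables shows that, up to errors of order $\epsilon^H$ in $L^p$,
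\[
\frac1{2\epsilon}\int_0^tF(y_s,W_{s-\epsilon,s+\epsilon})\,ds\ \text{ equals }\ \frac1\epsilon\int_0^{t-\epsilon}A_{s,s+\epsilon}\,ds,
\]
and $I_{0,t}$ equals $\frac1\epsilon\int_0^{t-\epsilon}I_{s,s+\epsilon}\,ds$. The integral $\frac1\epsilon\int_0^{t-\epsilon}E_s\,ds$ is the average over $s\in[0,\epsilon)$ of the sums $\sum_jE_{s+j\epsilon}$, each of which has at most $t/\epsilon$ terms. Since $E_s$ is odd under reversal, Lemma \ref{odd} gives
\begin{equation}\label{reg}
\Big\|I_{0,t}-\frac1{2\epsilon}\int_0^tF(y_s,W_{s-\epsilon,s+\epsilon})\,ds\Big\|_p\lesssim\epsilon^{\gamma-\frac12}.
\end{equation}

Take $F(y,w)=\nabla\phi(x)\cdot w(x)$ and put
\[
q=\phi(Y_t)-\phi(Y_0)-\kappa\int_0^t\Delta\phi(Y_s)\,ds-\frac1{2\epsilon}\int_0^t\nabla\phi(Y_s)\cdot W_{s-\epsilon,s+\epsilon}(Y_s)\,ds .
\]
By It\^o's formula, $q$ is the difference estimated in (\ref{reg}) plus an It\^o integral against $B$. The latter has zero mean given $Y_0$ and $U$. Hence
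\begin{equation}\label{defect}
\big\|\E[\theta_0(Y_0)\,q\mid X^m]\big\|_2\lesssim\epsilon^{\gamma-\frac12}\|\theta_0\|_{L^2}.
\end{equation}
The square of the left side is $\E[\theta_0(Y_0)\theta_0(Y'_0)qq']$, where $q'$ is built from $Y'$. So (\ref{defect}) passes to the limit $m\to\infty$, first for continuous $\theta_0$ and then by density. The same is true of (\ref{one}).

Now $(\theta^{M,\kappa}_s,\phi)=\E[\theta_0(Y_0)\phi(Y_s)\mid X]$. Thus $\E[\theta_0(Y_0)q\mid X]$ is exactly the difference between the two sides of (\ref{weak}), taken before the limit in $\epsilon$, for $\theta^{M,\kappa}$ and $W^M$. Also, by (\ref{one}), for $|t-s|\le1$,
\[
\|(\theta_t^{M,\kappa}-\theta_s^{M,\kappa},\phi)\|_2\lesssim|t-s|^H\|\nabla\phi\|_\infty\|\theta_0\|_{L^2}.
\]
Since $\|\theta_t^{M,\kappa}\|_{L^2}\le\|\theta_0\|_{L^2}$, a diagonal argument gives the weakly convergent subsequence. Adaptedness and weak continuity are preserved in the limit.

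For fixed $\epsilon$, the difference in (\ref{weak}) is affine in $\theta$, and $W^M\to W$ strongly. It therefore converges weakly in $L^2(\Omega)$ along the subsequence. The bound $C\epsilon^{\gamma-1/2}$ passes to the limit, and Theorem \ref{exist} follows.

Part (1) of Corollary \ref{cor} follows by weak lower semicontinuity. In part (2), tightness follows from (\ref{one}) and Kolmogorov's criterion. By (\ref{reg}) with $\chi$ the identity, for $\kappa\le1$,
\[
\Big\|Y_{0,t}-\frac1{2\epsilon}\int_0^tW^M_{s-\epsilon,s+\epsilon}(Y_s)\,ds\Big\|_2\lesssim\epsilon^{\gamma-\frac12}+\sqrt\kappa .
\]
The variable inside the norm is a continuous functional of $(W^M,Y)$, so Fatou's lemma gives the equation, and likewise for $Y'$. The last bound follows from (a), since $\frac1{2\delta}=\frac H{1-2\alpha H}$. \qed

\subsection{Proof of Theorem \ref{cons}}
Fix $\frac1{2H}-1<\beta<\min(\alpha-1,1)$, $\gamma=(1+\beta)H$, $p>2/H$ and $\kappa>0$.

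\smallskip
\noindent\textbf{Step 1: close particles rarely separate.} Define
\[
\mathsf b=\sup_{\rho\ge\sqrt\kappa,\ h\le1}\rho^{-n/p}h^{-H}\Big\|\mathbf 1_{\{|r_0|\le\rho\}}\min\Big(1,\frac{|r_h-r_0|}\rho\Big)\Big\|_p .
\]
It is finite by (\ref{one}). We show that $\mathsf b\lesssim1$. The values $\rho\ge\frac12$ contribute $O(1)$ by (\ref{one}), so let $\rho<\frac12$.

Let $\chi:\R^n\to[0,1]$ be smooth, equal to $1$ on the unit ball, and supported in the ball of radius $2$. Put $\Phi(r)=\chi(r/\rho)\,(r/\rho,1)\in\R^{n+1}$. The variable inside the norm is bounded by $C|\Phi(r_h)-\Phi(r_0)|$. By It\^o's formula, $\Phi(r_h)-\Phi(r_0)$ is the sum of $I_{0,h}$, for
\[
F(y,w)=D\Phi(x-x')\,\big(w(x)-w(x')\big),
\]
and of the terms coming from $B$ and $B'$. By stationarity and Burkholder's inequality, the $L^p$ norm of the latter is at most
\[
C\rho^{n/p}\big(\sqrt{\kappa h}/\rho+\kappa h/\rho^2\big)\lesssim\rho^{n/p}h^H .
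\]

With $r=x-x'$, write $w(x)-w(x')=\int_0^1Dw(x-\tau r)\,r\,d\tau$. This gives $|F(y,w)|\lesssim\|w\|_{C^1}\mathbf 1_{\{|r|\le2\rho\}}$ and
\[
|F(y,w)-F(\tilde y,w)|\lesssim\|w\|_{C^{1+\beta}}\mathbf 1_{\{|r|\wedge|\tilde r|\le2\rho\}}\Big(|x-\tilde x|^\beta+\min\Big(1,\frac{|r-\tilde r|}\rho\Big)^\beta\Big).
\]
For fixed $s$, the point $Y'_s$ is uniform given $W$ and the path $Y$. So the event $\{|r_s|\le2\rho\}$ is independent of $(W,Y)$ and has probability $O(\rho^n)$.

We estimate the first term in the bracket by (\ref{Wmom}) and (\ref{one}). For the second, we use H\"older's inequality with exponents $\frac p{1-\beta}$ and $\frac p\beta$, and the definition of $\mathsf b$ at the scale $2\rho$. By reversibility, the indicator in that definition may be placed at either end of the time interval. Thus Lemma \ref{sew} applies with $\Gamma\lesssim\rho^{n/p}(1+\mathsf b^\beta)$. Also $\|A_{0,h}\|_p\lesssim\rho^{n/p}h^H$. Hence $\mathsf b\lesssim1+\mathsf b^\beta$, and so $\mathsf b\lesssim1$. In particular,
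\begin{equation}\label{sep}
\PP\big(|r_h|>2\rho\ \big|\ |r_0|<\rho\big)\lesssim h^{pH},\qquad\sqrt\kappa\le\rho\le1,\quad h\le1 .
\end{equation}
This bound passes to the limit $m\to\infty$.

\smallskip
\noindent\textbf{Step 2: iteration.} Let $Q_\rho$ be the average over balls of radius $\rho$, and let $\cK=\cK_{s,s+h}$. Let $\phi$ be a function on $\T^n$, possibly depending on $X$, with $|\phi|\le1$ and Lipschitz constant at most a deterministic number $\Lambda$. The quantity $2\|\phi\|_{L^2}^2-2(\cK\phi,Q_\rho\cK\phi)$ is the average of
\[
\big|\phi(\varphi_{s,s+h}^{-1}(x))-\phi(\varphi'^{-1}_{s,s+h}(x'))\big|^2
\]
over $B$, $B'$ and the pairs with $|x-x'|<\rho$. The inverse flows have the law of the flows, so (\ref{sep}) bounds its expectation by $C(\Lambda^2\rho^2+h^{pH})$. As $\cK$ and $Q_\rho$ are contractions, the same quantity dominates both $\|\phi\|_{L^2}^2-\|\cK\phi\|_{L^2}^2$ and $\|\cK\phi-Q_\rho\cK\phi\|_{L^2}^2$.

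By density and scaling, we may assume that $\theta_0$ is bounded by $1$ and $1$-Lipschitz. Take a large integer $J$, and put $h=t/J$ and $e=h^{pH/2}$. Assume $\kappa\le e^{2J}$, and define
\[
\phi_0=\theta_0,\qquad\phi_{j+1}=Q_{e^{j+1}}\cK_{jh,(j+1)h}\phi_j,\qquad 0\le j<J .
\]
Then $|\phi_j|\le1$, and the Lipschitz constant of $\phi_j$ is at most $Ce^{-j}$. In $L^2(\Omega\times\T^n)$, each application of $\cK$ therefore reduces the norm by at most $Ce$, and each application of $Q$ moves the function by at most $Ce$. Consequently, in this space, $\phi_J$ has norm at least $\|\theta_0\|_{L^2}-CJe$ and lies within $CJe$ of $\theta_t^{M,\kappa}$. The constants do not depend on $M$, and $Je\to0$ as $J\to\infty$ because $pH>2$. This proves the theorem. \qed

\section{Appendix}\label{app}

\subsection{Proof of Lemma \ref{frame}}
In both families, the $Z_\iota$ are divergence-free. There are $O(N^n)$ of them. Each has at most four Fourier modes, whose frequencies have length between $N-1$ and $2N+1$ and whose coefficients are $O(N^{-n/2})$. Each frequency occurs in $O(1)$ members of the family. In particular,
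\[
\sum_\iota|Z_\iota|^2\lesssim1,\qquad\sum_\iota|\nabla Z_\iota|^2\lesssim N^2 .
\]
Translations act orthogonally on each family. So the matrix
\[
\Sigma_{ab}(x-x')=\sum_\iota Z_\iota^a(x')Z_\iota^b(x)
\]
depends only on $x-x'$. It has $O(N^n)$ non-zero Fourier coefficients, each of size $O(N^{-n})$. Hence $\|\Sigma\|_{L^2}\lesssim N^{-n/2}$.

We claim that $\Sigma(0)\ge cI$ for large $N$. Let $\zeta\in\R^n$. By the symmetries of the lattice,
\[
\sum_{j\in\cN}(\zeta\cdot V_j)^2=\frac12\Big(1-\frac1n\Big)|\zeta|^2\sum_{N\le|k|<2N}|k|^{-n-2\alpha}\asymp N^{-2\alpha}|\zeta|^2 .
\]
This settles the first family. For the second, note that $\sum_{i\in\cN_1}V_i\otimes V_i=(n-1)I$. Therefore
\[
\sum_{i,j}\big(\zeta\cdot(V_i\cdot\nabla)V_j\big)^2=(n-1)\sum_{j\in\cN}|\nabla(\zeta\cdot V_j)|^2\asymp N^{2-2\alpha}|\zeta|^2 .
\]
The other half of the bracket satisfies $\sum_{i,j}|(V_j\cdot\nabla)V_i|^2\lesssim N^{-2\alpha}$. The claim follows.

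Write $\Pi_K\phi=\phi_1+\phi_2$, where $\phi_1$ contains the frequencies $(\eta_1,\eta_2)$ with $|\eta_1|_\infty\ge K$. In $\phi_2$ we then have $|\eta_2|_\infty\ge K$. The two parts are treated in the same way, with $x$ and $x'$ exchanged, so we consider $\phi_1$. Put
\[
F=\Sigma(0)^{-1}\nabla_x\Delta_x^{-1}\phi_1,\qquad G_\iota\phi_1=Z_\iota(x)\cdot F(x,x') .
\]
Then $K\|F\|+\|\nabla F\|\lesssim\|\phi_1\|$, which gives the bounds on $G$. Since $Z_\iota$ is divergence-free,
\[
\sum_\iota\widehat Z_\iota G_\iota\phi_1=\operatorname{div}_x(\Sigma(0)F)+\sum_{a,b}\Sigma_{ab}(x-x')\,\partial_{x'_a}F^b=:\phi_1+R\phi_1 .
\]
The frequencies of $R\phi_1$ in $x'$ have length at least $N-1-2\sqrt nK$. So $P_KR\phi_1=0$ if $L_0$ is large. Finally, Bernstein's inequality in $x'$ gives
\[
\|R\phi_1\|^2\lesssim\|\Sigma\|_{L^2}^2\int\sup_{x'}|\nabla_{x'}F(x,x')|^2dx\lesssim N^{-n}K^n\|\phi_1\|^2 .
\]
This proves the lemma. \qed

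\end{document}
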